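\documentclass{amsart}
\usepackage{amssymb, amsfonts, amsmath, amsthm, a4wide}
\usepackage[all]{xy}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{\sc Lemma}
\newtheorem{Corollary}[Theorem]{\sc Corollary}
\newtheorem{Definition}[Theorem]{\sc Definition}
\newtheorem{Remark}[Theorem]{\sc Remark}

\def\C{{\mathbb{C}}}
\def\L{{\mathbb{L}}}
\def\Z{{\mathbb{Z}}}
\def\F{{\mathbb{F}}}
\def\P{{\mathbb{P}}}
\def\Gm{{\mathbb{G}_m}}
\def\Om{{\Omega^*}}
\def\cB{{\mathcal{B}}}
\def\cO{{\mathcal{O}}}
\def\cX{{\mathcal{X}}}
\def\cY{{\mathcal{Y}}}
\def\cZ{{\mathcal{Z}}}
\def\Ka{K_{\mathrm{alg}}}
\def\Kt{K_{\mathrm{top}}}
\def\pf{{\noindent{\sc Proof: }}}
\newcommand\ra{\rightarrow}
\newcommand{\BP}[1]{BP\langle #1\rangle}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\coker}{coker}
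\DeclareMathOperator{\cl}{cl}

\begin{document}

\title[Classifying spaces of connected groups at height two]{Algebraic Cobordism of Classifying Spaces\\ of Connected Groups at Height Two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the algebraic and the complex cobordism of $BG$ agree at chromatic heights one and two, for every connected complex linear algebraic group $G$ and every prime $p$. In particular the algebraic and topological Morava $K$-theories $K(2)^*(BG)$ are isomorphic, and $K(2)^*(BG)$ is concentrated in even degrees for every compact connected Lie group. Both statements are known to fail for finite groups. We deduce that, for connected $G$, Totaro's map $CH^*(BG)/p \ra MU^*(BG)\hat\otimes_{MU^*}\F_p$ is surjective in codimension less than $p^2+p$. The main tool is a Tsen--Lang theorem for Morava $K$-theory. It gives every field of characteristic zero an extension which creates no new $K(2)$-points on projective varieties, has cohomological dimension at most two, and over which period equals index.
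\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a linear algebraic group over $\C$. Totaro \cite{tot99} defined the Chow ring of $BG$ by approximating $BG$ with quotients of open subsets of representations. He constructed a cycle class map
\[ CH^*(BG) \ra MU^*(BG)\hat\otimes_{MU^*}\Z , \]
and conjectured that it is an isomorphism at a prime $p$ whenever $MU^*(BG)$ is concentrated in even degrees at $p$. Deshpande \cite{des09} carried the construction over to the algebraic cobordism $\Om(-)$ of Levine and Morel \cite{levmor07}, and asked when
\begin{align}\label{question} \Om(BG) \ra MU^*(BG) \end{align}
is an isomorphism; see also Yagita \cite{yag05}. He showed that it is one for $GL(n)$, $SL(n)$, $Sp(2n)$, $O(n)$, $SO(2n+1)$, finite abelian groups and the quaternion group of order 8.

Most of what is known about these maps comes from computing both sides for one group at a time. Among connected groups there are such computations for $SO(2n)$ \cite{fie12}, for $G_2$ and $Spin(7)$ \cite{gui07,konyag93}, and for $PGL(p)$ \cite{kamyag08,vis07}. The general results come from $K$-theory, that is, from chromatic height one. By theorems of Atiyah--Segal and Merkurjev, the algebraic and the topological $K$-theory of $BG$ both equal the completed representation ring. Totaro used this to show that the cycle class map is surjective at $p$ in codimension at most $p$, and bijective in codimension at most $2$ (\cite{tot99}, section 3). At height two there can be no theorem for all groups. Hopkins, Kuhn and Ravenel \cite{hkr00} expected the Morava $K$-theories $K(n)^*(BG)$ to be concentrated in even degrees, but Kriz \cite{kri97} found a finite group with an odd class in $K(2)^*(BG)$.

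We show that connected groups behave well at height two. For every connected $G$ and every $p$, the map (\ref{question}) induces an isomorphism
\[ \Om(BG)\,\hat\otimes_{\L}\,K(2)^* \;\cong\; K(2)^*(BG), \]
where the left side is the inverse limit of $\Om(-)\otimes_\L K(2)^*$ over the approximations of $BG$ [Theorem \ref{main}]. The same holds for Morava $E$-theory of height two. So the evenness expected by Hopkins, Kuhn and Ravenel does hold at height two for all compact connected Lie groups, and every class is algebraic. This covers $PGL(n)$ for all $n$, the spin and half-spin groups, $E_8$, and all central quotients of products of simple groups, at their torsion primes. As an application we prove that for connected $G$ the map
\[ CH^*(BG)/p \ra MU^*(BG)\hat\otimes_{MU^*}\F_p \]
is surjective in all topological degrees less than $2(p^2+p)$, with no evenness hypothesis [Theorem \ref{cycle}]. We do not settle Totaro's conjecture itself. We prove nothing about injectivity of the cycle class map, and the method stops at height two [Remark \ref{three}].

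The proof computes neither side of (\ref{question}). A projective morphism whose generic fibre has a point in the sense of $K(2)$-theory is injective on the kernel and on the cokernel of the comparison map. We may therefore study the generic $G$-torsor over a field where every such point has become rational. This field turns out to resemble the function field of a surface [Theorems \ref{tsen} and \ref{surface}]. Over it, groups which are not of type $A$ are isotropic, and this reduces the problem to type $A$. In type $A$ we show by induction that a class in the kernel or cokernel depends only on the Brauer classes and determinants of a torsor. The Merkurjev--Suslin theorem then reduces the problem to abelian groups.

Several of the ideas have precedents. Points in Morava $K$-theory are studied by Vishik \cite{vis23}. Sechin and Semenov \cite{secsem21} related the $K(2)$-motives of twisted flag varieties to Tits algebras and the Rost invariant. Lavrenov and Sechin \cite{lavsec25} use field extensions that Morava motives do not detect. Our tower of function fields is of the kind introduced by Merkurjev \cite{mer91}. The proof that period equals index adapts the argument of Artin \cite{art82} for periods $2$ and $3$ over $C_2$ fields.

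The paper is organized as follows. Section 2 sets up the comparison map and proves three lemmas about covers. Section 3 constructs the fields and studies their arithmetic. Groups of type $A$ are treated in section 4, and all connected groups in section 5. Section 6 gives the application to the cycle class map.

\section{Cobordism with Periodic Coefficients}

In this section we fix notation, recall the properties of $\Om(-)$ that we need, and describe the covers along which the comparison can be tested. Varieties are quasi-projective. They are defined over $\C$, except in section \ref{fields}.

Fix a prime $p$. Let $\L=\Om(pt)=MU^*$ be the Lazard ring. Let $v_i\in\L$ be the coefficient of $x^{p^i}$ in the $p$-series $[p](x)$, and let $I_n=(p,v_1,\dots,v_{n-1})$. This is a prime ideal. We write $m_p$ for the largest power of $p$ dividing an integer $m\geq1$. For $n\geq1$ we have
\begin{align}\label{series}
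[m](x)\equiv c\,v_n^{e}\,x^{m_p^{\,n}}+\text{higher terms}\pmod{I_n}
\end{align}
for some $c\in\F_p^\times$ and $e\geq0$.

\subsection{Degrees and Supports}\label{supports}

Let $X$ be smooth and connected over a field of characteristic zero. Restriction to the generic point gives the degree map $\deg:\Om(X)\ra\L$. Its kernel is generated by classes of positive codimension and is nilpotent (\cite{levmor07}, section 4.4). So $\deg$ also equals the restriction to any rational point.

Suppose that $z\in\Om(X)$ vanishes on the complement of a closed subset $Z$. Let $g_k:Y_k\ra X$ be projective morphisms from smooth varieties, such that every point of $Z$ lifts to some $Y_k$ with the same residue field. Then
\begin{align}\label{envelope} z=\sum_k g_{k*}z_k \quad\text{for some } z_k\in\Om(Y_k). \end{align}
Indeed, $z$ comes from $\Omega_*(Z)$ by the localization sequence (\cite{levmor07}, 3.2.7). By the generalized degree formula (\cite{levmor07}, 4.4.7), this group is generated over $\L$ by any choice of resolutions of the irreducible subvarieties of $Z$. We can choose each resolution so that it maps to some $Y_k$.

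\subsection{The Comparison Map}

\begin{Definition} A \emph{finite theory of height $n\geq1$} is an $MU$-module spectrum $K$ with finite homotopy groups, such that a power of $I_n$ annihilates $K^*$ and $v_n$ acts bijectively on $K^*$.
\end{Definition}

Examples are $K(n)$ and the quotients $E_n/(p^a,v_1^a,\dots,v_{n-1}^a)$ of a Morava $E$-theory with finite residue field. Fix a finite theory $K$ of height $n$. For a smooth variety $X$ put
\[ \Ka(X)=\Om(X)\otimes_\L K^*, \qquad \Kt(X)=K^*(X(\C)), \]
where $\Omega^i$ is placed in degree $2i$. The realization $\Om(X)\ra MU^*(X(\C))$ induces a map $\cl:\Ka(X)\ra\Kt(X)$. We define the \emph{defect} of $X$ as
\[ D(X)=\ker(\cl)\oplus\coker(\cl). \]
Both theories are modules over $\Om(X)$ and have pullbacks and projective pushforwards. They satisfy the projection formula, transversal base change, homotopy invariance for affine bundles, and the projective bundle formula. The map $\cl$ respects this structure, so $D$ inherits all of it.

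Since $X(\C)$ has the homotopy type of a finite complex, $\Ka(X)$ and $\Kt(X)$ are modules over
\[ \Lambda(X)=\Om(X)[v_n^{-1}]/I_n^N \]
for a large $N$. If $X$ is connected, we call $z\in\Om(X)$ a \emph{unit} when $\deg z\equiv c\,v_n^e$ modulo $I_n$ for some $c\in\F_p^\times$ and $e\geq 0$. Such a class is invertible in $\Lambda(X)$.

\subsection{Classifying Spaces and Quotient Stacks}

By a \emph{stack} we mean a quotient $\cX=[X/G]$, where $X$ is a smooth variety with a linearized action of a linear algebraic group $G$. Choose a faithful representation $W$ of $G$, and let $U_j\subset\Hom(\C^j,W)$ be the open set of surjections. The smooth varieties $X_j=(X\times U_j)/G$ are the \emph{approximations} of $\cX$. By localization and homotopy invariance, the restrictions $\Om(X_{j+1})\ra\Om(X_j)$ are surjective. Their inverse limit $\Om(\cX)$ is the equivariant cobordism of \cite{des09}; see \cite{helmal13}.

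For $h=\Ka$, $\Kt$ or $D$, we let $h(\cX)$ denote the \emph{pro-group} $\{h(X_j)\}_j$. By the double fibration argument (\cite{tot99}, \cite{helmal13}), it depends only on $\cX$ and is functorial for morphisms of stacks. The properties listed above carry over to stacks. A morphism into $h(\cX)$ is zero as soon as its pullback to every approximation is zero. We will write identities between morphisms of pro-groups in terms of an element $\xi$, which is understood to live on a sufficiently deep approximation.

A $G$-torsor $E$ on $\cX$ gives a morphism $E^*:D(BG)\ra D(\cX)$. Our aim is to show that $D(BG)=0$. This means that $E^*=0$ for the tautological torsor $E$ on each $U_j/G$. If $L$ is a Levi subgroup of $G$, then $D(BG)\cong D(BL)$ by homotopy invariance.

\subsection{Covers}

\begin{Lemma}\label{projective} Let $f:\cY\ra\cX$ be a projective morphism of stacks, with $\cX$ connected. Suppose that $f_*y$ is a unit for some $y\in\Om(\cY)$. Then $f^*$ is split injective on $\Ka$, $\Kt$ and $D$.
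\end{Lemma}

\pf We have $f_*(y\cdot f^*\xi)=f_*(y)\cdot\xi$. \qed

\begin{Lemma}\label{roots} Let $L$ be a line bundle on $\cX$. Let $\cX'\ra\cX$ be the stack of line bundles $M$ with an isomorphism $M^{\otimes m}\cong L$. Put $x=c_1(M)$ and $d=m_p^{\,n}$. Then for $h=\Ka$, $\Kt$ or $D$, the map
\[ h(\cX)^{\oplus d}\ra h(\cX'),\qquad (\xi_0,\dots,\xi_{d-1})\mapsto\sum_i\xi_i\,x^i \]
is an isomorphism.
\end{Lemma}

\pf The map is natural, so we may assume that $\cX$ is a connected variety $X$. The case of $D$ follows from the other two. The stack $\cX'$ is approximated by the complements $X'_k$ of the zero sections of $\cO(m)\otimes L^{-1}$ over $X\times\P^{k-1}$. The first Chern class of this line bundle is a power series $f(x)$ over $\Lambda(X)$. By (\ref{series}), its coefficients below $x^d$ are nilpotent and its coefficient of $x^d$ is invertible. By Weierstrass preparation, $f$ is an invertible series times a monic polynomial $P$ of degree $d$ with nilpotent lower coefficients. In particular $P$ divides $x^a$ for some $a$.

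Consider multiplication by $P$ on $h(X)[x]/(x^k)$. For $h=\Ka$, the localization sequence identifies $h(X'_k)$ with its cokernel. For $h=\Kt$, the Gysin sequence presents $h(X_k')$ as an extension of its kernel by its cokernel. If $k\geq a$, the cokernel is $\bigoplus_{i<d}h(X)x^i$. The kernels form the zero pro-group: if $P\eta=0$ modulo $x^{k+a}$, then $x^a\eta=0$ modulo $x^{k+a}$, and so $\eta=0$ modulo $x^k$. \qed

\medskip

Taking $L$ trivial gives $\cX'=\cX\times B\mu_m$. Together with the projective bundle formula, this shows that
\begin{align}\label{abelian} D(B\Gamma\times BT)=0 \end{align}
for every finite abelian group $\Gamma$ and every torus $T$. This is a form of the computation in section 5 of \cite{des09}.

\begin{Lemma}\label{ramified} Let $X$ be a smooth connected variety and $\Gamma$ a finite abelian group. Let $X'$ be a smooth $\Gamma$-variety with an invariant projective morphism $X'\ra X$ which is generically a $\Gamma$-torsor. Then $D(X)\ra D([X'/\Gamma])$ is split injective.
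\end{Lemma}

\pf Write $\Gamma=\prod\mu_{m_i}$ and $d_i=(m_i)_p^{\,n}$. By lemma \ref{roots}, $D(X\times B\Gamma)$ is a sum of copies of $D(X)$, indexed by the monomials $\prod x_i^{a_i}$ with $a_i<d_i$. Let $\rho$ extract the coefficient of $\prod x_i^{d_i-1}$. The morphism $f:[X'/\Gamma]\ra X\times B\Gamma$ is projective. For $\xi\in D(X)$ we have
\[ \rho f_*(\xi|_{[X'/\Gamma]})=\rho(f_*(1)\cdot\xi)=\lambda\xi, \]
where $\lambda\in\Lambda(X)$ is the coefficient of the same monomial in the image of $f_*(1)$ in the free $\Lambda(X)$-module $\Lambda(X)[[x_1,x_2,\dots]]/([m_i](x_i))$.

To see that $\lambda$ is invertible, restrict to a closed point of $X$ over which $X'$ is a torsor. There $f_*(1)$ is the class of $pt\ra B\Gamma$. This class is $\prod [m_i](x_i)/x_i$, by Quillen's formula (\cite{qui71}, section 4). (For one factor, view $\mu_m$ as the zero scheme of a section of $\cO(m)$ on the projective line. The class $t=c_1(\cO(1))$ satisfies $t^2=tx$ and pushes forward to $1$, so $[m](t)$ pushes forward to $[m](x)/x$.) By (\ref{series}), the degree of $\lambda$ is therefore congruent to $c\,v_n^e$ modulo $I_n$, with $c\neq0$. \qed

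\section{Fields Closed at a Given Height}\label{fields}

In this section we construct the fields over which torsors will be studied. All fields have characteristic zero, and $s\geq1$ is an integer. The class in $\L$ of a smooth projective variety is unchanged by any extension of the base field.

For a projective scheme $Y$ over a field $F$, let $I(Y)\subset\L$ be the image of $\Omega_*(Y)\ra\Omega_*(F)=\L$. This ideal is additively generated by the classes of the smooth projective $F$-varieties that map to $Y$.

\begin{Definition} We say that $Y$ has a \emph{$K(s)$-point} if $I(Y)\not\subset I_s$. A field $F$ is \emph{$s$-closed} if every projective $F$-scheme with a $K(s)$-point has a rational point.
\end{Definition}

\begin{Lemma}\label{unit} Let $f:Y\ra X$ be a projective morphism of smooth varieties, with $X$ connected. Suppose that the generic fibre has a $K(s)$-point, and let $1\leq n\leq s$. Then there is $y\in\Om(Y)$ with $\deg f_*y\equiv c\,v_n^e$ modulo $I_n$, for some $c\in\F_p^\times$ and $e\geq0$.
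\end{Lemma}

\pf Let $Y_\eta$ be the generic fibre. A Landweber--Novikov operation takes $[Z]$ to the pushforward of a characteristic class of $Z$. Hence $I(Y_\eta)$ is stable under these operations. Its image in $\L/I_n$ is nonzero, and a nonzero element of least dimension in this image is primitive. The primitives of $\L/I_n$ form the ring $\F_p[v_n]$ \cite{lan73}. So some class in $\Omega_*(Y_\eta)$ has the required degree. It extends to $Y$ by spreading out and resolving singularities. \qed

\begin{Lemma}\label{tower} Let $X$ be a smooth connected projective $F$-variety with a $K(s)$-point, and let $Y$ be a projective $F$-scheme. If $Y_{F(X)}$ has a $K(s)$-point, then so does $Y$.
\end{Lemma}

\pf Choose $\lambda\in I(Y_{F(X)})$ and $\mu\in I(X)$ outside $I_s$. The image of $\Omega_*(X\times Y)$ in $\Om(X)$ is an ideal. It contains a class of degree $\lambda$, which differs from $\lambda$ by a nilpotent element. So it contains $\lambda^k$ for some $k$. Hence $\lambda^k\mu\in I(X\times Y)\subset I(Y)$, and $\lambda^k\mu\notin I_s$ because $I_s$ is prime. \qed

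\begin{Lemma}\label{closure} Every field $F$ has an $s$-closed extension $F_\infty$ such that each projective $F$-scheme with an $F_\infty$-point has a $K(s)$-point.
\end{Lemma}

\pf Call an extension $F'/F$ \emph{harmless} if a projective $F$-scheme $Y$ has a $K(s)$-point whenever $Y_{F'}$ has one. A tower of harmless extensions is harmless. So is the union of an increasing chain, since a $K(s)$-point is witnessed by a single morphism from a smooth projective variety.

Well-order the smooth projective $F$-varieties whose class is not in $I_s$, and run through them by transfinite recursion, taking unions at limit stages. Over the field constructed so far, the next variety has a component whose class is not in $I_s$. Pass to the function field of that component. This step is harmless by lemma \ref{tower}. We obtain a harmless extension $F_1/F$ over which every projective $F$-scheme with a $K(s)$-point has a rational point. Repeat the construction to get $F_1\subset F_2\subset\cdots$, and let $F_\infty$ be the union. \qed

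\medskip

We call such a field $F_\infty$ an \emph{$s$-closure} of $F$.

\begin{Theorem}\label{tsen} Let $F$ be an $s$-closed field.
\begin{enumerate}
\item Every finite extension of $F$ has degree a power of $p$, and is $s$-closed.
\item Homogeneous forms of positive degrees $d_1,\dots,d_r$ in $N$ variables over $F$ have a nontrivial common zero if $N>\sum_i (d_i)_p^{\,s}$. In particular $F$ is a $C_s$ field.
\end{enumerate}
\end{Theorem}

\pf (1) The spectrum of an extension of degree prime to $p$ has a $K(s)$-point, so such an extension is trivial. By Sylow's theorem, all finite extensions have $p$-power degree.

Let $F'/F$ be finite, and let $Z$ be a smooth projective $F'$-variety with $[Z]\notin I_s$. Over an algebraic closure, the Weil restriction $R_{F'/F}Z$ is the product of the conjugates of $Z$. Its class is therefore $[Z]^{[F':F]}$, which is not in $I_s$. So it has an $F$-point, and $Z$ has an $F'$-point.

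(2) Let $Y\subset\P^{N-1}$ be the zero scheme of the forms. Put $x=c_1(\cO(1))$ and $k=N-1-\sum(d_i)_p^{\,s}\geq0$, and consider
\[ z=x^k\prod_i[d_i](x)\ \in\ \Om(\P^{N-1})=\L[x]/(x^N). \]
The product is the top Chern class of $\bigoplus\cO(d_i)$, which has a nowhere zero section outside $Y$. So $z$ comes from $\Omega_*(Y)$. By (\ref{series}), $z\equiv c\,v_s^e\,x^{N-1}$ modulo $I_s$, with $c\neq0$. Since $x^{N-1}$ is the class of a point, $I(Y)$ contains an element congruent to $c\,v_s^e$. Thus $Y$ has a $K(s)$-point, and hence a rational point. \qed

\begin{Theorem}\label{surface} Let $F$ be a $2$-closed field.
\begin{enumerate}
\item The reduced norm $A^\times\ra F^\times$ is surjective for every central simple $F$-algebra $A$, and $F$ has cohomological dimension at most $2$.
\item The index of every central simple $F$-algebra equals its period.
\item Every absolutely almost simple $F$-group which is not of type $A$ is isotropic.
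\end{enumerate}
\end{Theorem}

\pf (1) We may assume that $A$ is a division algebra, say of degree $m$. For $t\in F^\times$, the form $\Nrd(a)-tz^m$ has $m^2+1$ variables, so it has a nontrivial zero. As $A$ is a division algebra, $z\neq0$ there. So $t$ is a reduced norm. The same holds over all finite extensions of $F$. By a theorem of Merkurjev and Suslin, this is equivalent to $\mathrm{cd}(F)\leq2$ (\cite{ser97}, II.4.5).

(2) By theorem \ref{tsen}(1), $\Br(F)$ is $p$-primary and $\mu_p\subset F$. Let $A$ and $B$ be division algebras of degree $p$. We look for $a\in A$ and $b\in B$ of reduced trace zero with the same reduced characteristic polynomial. These are equations of degrees $2,3,\dots,p$ in $2(p^2-1)$ variables. Since
\[ 2(p^2-1)>(p-2)+p^2, \]
there is a solution $(a,b)\neq(0,0)$. If one of $a,b$ were zero, the other would be nilpotent and hence zero. So both are nonzero of trace zero, and therefore noncentral. They generate isomorphic fields of degree $p$, and this field splits $A\otimes B$. Hence the classes of index dividing $p$ form a subgroup of $\Br(F)$. By the Merkurjev--Suslin theorem \cite{mersus82}, it contains every class of period $p$.

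Now let $\alpha$ have period $p^k$. Then $p^{k-1}\alpha$ is split by an extension $F'$ of degree $p$. The field $F'$ is $2$-closed, and the period of $\alpha_{F'}$ divides $p^{k-1}$. By induction on $k$, the index of $\alpha$ divides $p^k$.

(3) Colliot-Th\'el\`ene, Gille and Parimala prove the following (\cite{cgp04}, Theorem 2.1). Let $F$ have characteristic zero and cohomological dimension at most $2$, and suppose that index equals period over all finite extensions of $F$. Then a semisimple $F$-group without factors of type $E_8$ is isotropic unless it is purely of type $A$. The hypotheses hold by (1), (2) and theorem \ref{tsen}(1).

It remains to treat $E_8$. The nilpotent cone in the $248$-dimensional Lie algebra is cut out by invariant forms of degrees $2,8,12,14,18,20,24,30$. The sum $\sum(d_i)_p^2$ equals $176$ for $p=2$, $112$ for $p=3$, $56$ for $p=5$ and $p=7$, and $8$ for larger $p$. By theorem \ref{tsen}(2), the Lie algebra contains a nonzero nilpotent element over $F$. By the Jacobson--Morozov theorem, the group is isotropic. \qed

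\begin{Remark}\label{three} \emph{Part (2) fails for $3$-closed fields. Take $p=2$, and let $Y$ be the Albert quadric of a biquaternion division algebra. The invariant ideal $I(Y)$ is proper by Springer's theorem, and it is generated in dimensions at most $4$. As $v_3$ has dimension $7$, the argument of lemma \ref{unit} gives $I(Y)\subset I_3$. So the algebra still has index $4$ over a $3$-closure.}
\end{Remark}

\section{Groups of Type A}\label{typeA}

From now on $K$ is a finite theory of height $n\in\{1,2\}$. In this section we consider the groups
\[ G=H/S,\qquad H=GL(n_1)\times\cdots\times GL(n_r), \]
where $S$ is a subtorus of the centre of $H$. Let $\chi_i$ be the character by which $S$ acts on the $i$th standard representation. The $\chi_i$ generate the character group $\hat S$.

The liftings of a $G$-torsor $E$ on $\cX$ to an $H$-torsor form an $S$-gerbe over $\cX$. This gerbe carries vector bundles $W_i$ of rank $n_i$ and \emph{weight} $\chi_i$, which means that $S$ acts on $W_i$ through $\chi_i$. Conversely, an $S$-gerbe with such bundles defines a $G$-torsor. Bundles of weight zero descend to $\cX$. The Grassmann bundles $\Gr(k,W)$ of a bundle $W$ of any weight also descend, to smooth projective morphisms to $\cX$.

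The Levi subgroups of proper parabolic subgroups of $G$ have the same form, with a smaller value of $\sum(n_i-1)$. We argue by induction on this number, and so in the next two lemmas we assume that
\begin{align}\label{induction} D(BP)=0\quad\text{for every proper parabolic subgroup } P\subset G. \end{align}
Then $E^*:D(BG)\ra D(\cX)$ is zero whenever some $W_i$ has a subbundle of rank strictly between $0$ and $n_i$.

\begin{Lemma}\label{nowhere} Let $E$ and $E'$ be $G$-torsors on a smooth variety $X$ with the same gerbe and the same bundles, except that the $i$th bundles are $W$ and $W'$. If there is a nowhere zero homomorphism $W\ra W'$, then $E^*=E'^*$ on $D(BG)$.
\end{Lemma}

\pf Put $m=n_i$, and consider $\pi:Q=\Gr(m,W\oplus W')\ra X$. Using the tautological subbundle $T$ as the $i$th bundle defines a $G$-torsor $E_T$ on $Q$. Let $\sigma:X\ra Q$ be the section $T=W$.

The open set $Q^0$ where $T\cap W'=0$ is the total space of the vector bundle $\Hom(W,W')$ on $X$, and $\sigma$ is its zero section. So the restriction of $\sigma_*(1)$ to $Q^0$ is the pullback of the top Chern class of $\Hom(W,W')$. This is zero by hypothesis.

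For $1\leq k\leq m$, let $Q_k$ parametrize the pairs $(U,T)$, where $U$ has rank $k$ and lies in both $W'$ and $T$. It is a Grassmann bundle over $\Gr(k,W')$, so it is smooth. Let $g_k:Q_k\ra Q$ be the projection. A point outside $Q^0$ lifts to some $Q_k$ with the same residue field, by taking $U=T\cap W'$. By (\ref{envelope}),
\[ \sigma_*(1)=\sum_{k=1}^m g_{k*}z_k,\qquad z_k\in\Om(Q_k). \]
If $k<m$, then $U$ is a proper nonzero subbundle of both $T$ and $W'$ on $Q_k$. So $g_k^*E_T^*$ and $g_k^*\pi^*E'^*$ are zero. The variety $Q_m$ is $X$, embedded as the section $T=W'$. The projection formula now gives
\begin{align*}
E^*\xi&=\pi_*\big(\sigma_*(1)\cdot E_T^*\xi\big)=z_m\cdot E'^*\xi,\\
E'^*\xi&=\pi_*\big(\sigma_*(1)\cdot \pi^*E'^*\xi\big)=z_m\cdot E'^*\xi .
\end{align*}
\qed

\begin{Lemma}\label{determinant} Let $E$ and $E'$ be $G$-torsors on a stack with the same gerbe, and with bundles $W_i$ and $W_i'$. If $\det W_i\cong\det W_i'$ for all $i$, then $E^*=E'^*$ on $D(BG)$.
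\end{Lemma}

\pf We may assume that the stack is a smooth connected variety $X$. Changing one bundle at a time, we may also assume that only the $i$th bundles $W$ and $W'$ differ. Put $m=n_i$, and identify the two determinants. In $\P(\Hom(W,W')\oplus\cO)$, with coordinates $(\phi:z)$, consider the locus $Y^0$ given by
\[ \det\phi=z^m,\qquad z\neq0 . \]
It is smooth over $X$. Let $Y$ be a resolution of its closure which is an isomorphism over $Y^0$.

Let $F_\infty$ be a $2$-closure of $\C(X)$. Over a field, two bundles of the same rank and weight are isomorphic. The automorphisms of $W$ are the units of the central simple algebra $\End(W)$, and the determinant is the reduced norm. By theorem \ref{surface}(1), there is an isomorphism $W\ra W'$ of determinant $1$ over $F_\infty$. So the generic fibre of $Y\ra X$ has a $K(2)$-point. By lemmas \ref{unit} and \ref{projective}, it suffices to prove the lemma after pulling back to $Y$.

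On $Y$ we have the line bundle $L=\cO(1)$, a section $z$ of $L$, and a homomorphism $\phi:W\ra W'\otimes L$ with $\det\phi=z^m$. Since $\phi$ and $z$ have no common zero, $\phi$ is nowhere zero. By lemma \ref{nowhere} we get $E^*=E''^*$, where $E''$ is the torsor whose $i$th bundle is $W'\otimes L$.

It remains to compare $E''$ with $E'$. Tensoring the $i$th bundle with a line bundle defines a morphism $\mu:BG\times B\Gm\ra BG$. By the projective bundle formula, $\mu^*\xi=\xi+\sum_{k\geq1}\theta_k(\xi)\,t^k$. Here $t$ is the universal first Chern class and the $\theta_k$ are endomorphisms of $D(BG)$. Hence
\[ E''^*\xi-E'^*\xi=\sum_{k\geq1}c_1(L)^k\cdot E'^*\theta_k(\xi), \]
and the sum is finite. The class $c_1(L)$ vanishes outside the divisor $z=0$. At each point of this divisor, $\phi$ is singular and nonzero. Its image therefore gives a lift of the point to $\Gr(k,W')$, for some $0<k<m$. By (\ref{envelope}), $c_1(L)$ is a sum of pushforwards from these Grassmann bundles. The pullback of $E'^*$ to each of them is zero. So $c_1(L)\cdot E'^*=0$ by the projection formula, and $E''^*=E'^*$. \qed

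\begin{Theorem}\label{A} For every group $G=H/S$ as above, $D(BG)=0$.
\end{Theorem}

\pf By induction we may assume (\ref{induction}), which is an empty condition when all $n_i=1$. Let $E$ be a $G$-torsor on a smooth connected variety $X$, with bundles $W_i$. We must show that $E^*=0$. We will first realize the gerbe and the determinants of $E$ on the classifying space of an abelian group, and then construct a second torsor from that space.

Put $F=\C(X)$. The generic class of the gerbe of $E$ is an element $\alpha$ of $H^2(F,S)=\Hom(\hat S,\Br F)$. The line bundle $\det W_i$ has weight $n_i\chi_i$, so $\alpha(n_i\chi_i)=0$. Thus $\alpha$ factors through the character group of the finite subgroup
\[ C=\bigcap_i\ker(n_i\chi_i)\subset S . \]
Write $\hat C=\bigoplus\Z/m_k$. By the Merkurjev--Suslin theorem, the image of the $k$th generator is a sum of symbols of degree $m_k$. Extracting roots of the entries of these symbols gives a torsor over $F$ under a finite abelian group $\Gamma$. The corresponding sums of cup products of characters give a class in $H^2(\Gamma,C)$ which pulls back to $\alpha$. Let
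\[ 1\ra S\ra\widetilde\Gamma\ra\Gamma\ra1 \]
be the central extension defined by this class. Since $n_i\chi_i$ is trivial on $C$, it extends to a character $\psi_i$ of $\widetilde\Gamma$.

Let $X'$ be an equivariant resolution of the normalization of $X$ in the $\Gamma$-torsor, and put $\cZ=[X'/\Gamma]$. By lemma \ref{ramified}, it is enough to show that $E^*$ becomes zero on $\cZ$. There are two $S$-gerbes on $\cZ$: that of $E$, and the pullback of $B\widetilde\Gamma\ra B\Gamma$. They agree at the generic point $\mathrm{Spec}\,F$, and hence on $\cZ$. Indeed, a generically trivial $\Gm$-gerbe on $\cZ$ is trivial, because a line bundle of weight one extends from a dense open substack as the reflexive hull of a coherent extension. We identify the two gerbes.

Put $\cB=B\Gamma\times(B\Gm)^r$, and give it the gerbe coming from $B\widetilde\Gamma$. Let $N_i$ be the tensor product of $\psi_i$ with the $i$th universal line bundle. It has weight $n_i\chi_i$. The line bundles $\det W_i\otimes\psi_i^{-1}$ have weight zero, so they define a morphism
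\[ b:\cZ\ra\cB\qquad\text{with}\qquad b^*N_i\cong\det W_i . \]

Choose representations $M_i$ of $\widetilde\Gamma$ of weight $\chi_i$ and dimension at least $n_i$. Let $q:\cY\ra\cB$ be the product of the Grassmann bundles $\Gr(n_i,M_i)$, with tautological subbundles $T_i$. Consider a $2$-closure of the function field of an approximation of $\cB$. Over it the period of $\End(M_i)$ divides $n_i$, because of the character $\psi_i$. By theorem \ref{surface}(2), the index also divides $n_i$. So $M_i$ has a subbundle of rank $n_i$ over this field, and the generic fibre of $q$ has a $K(2)$-point. Lemma \ref{unit} gives a class on the corresponding approximation of $\cY$ whose pushforward is a unit. We lift it to $y\in\Om(\cY)$. Then $q_*y$ is a unit.

Let $\cY'\ra\cY$ be the stack of $n_i$th roots $R_i$ of the weight zero line bundles $N_i\otimes(\det T_i)^{-1}$, for $i=1,\dots,r$. The bundles $T_i\otimes R_i$ have determinant $N_i$, and they define a $G$-torsor $E'$ on $\cY'$. Form the cartesian square
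\begin{align*}\xymatrix{
\cZ' \ar[r]^{b'} \ar[d]_{g} & \cY' \ar[d] \\
\cZ \ar[r]^{b} & \cB .
}\end{align*}
On $\cZ'$ the torsors $E$ and $E'$ have the same gerbe and the same determinants. By lemma \ref{determinant}, $g^*E^*=b'^*E'^*$.

Let $\rho:D(\cY')\ra D(\cY)$ extract the coefficient of $1$ in the decomposition of lemma \ref{roots}. Define $\tau:D(\cY')\ra D(\cB)$ by $\tau(\eta)=q_*(y\cdot\rho(\eta))$. The same formula, after base change along $b$, defines $\tau':D(\cZ')\ra D(\cZ)$. Since $q$ is smooth and $\rho$ is natural, we have $\tau'b'^*=b^*\tau$. Also $\tau'g^*$ is multiplication by the unit $b^*q_*y$. Therefore, on $\cZ$,
\[ (b^*q_*y)\cdot E^*=\tau'g^*E^*=\tau'b'^*E'^*=b^*\tau E'^* . \]
The right side factors through $D(\cB)$, which is zero by (\ref{abelian}). \qed

\section{Connected Groups}

In this section we prove the main theorem and give two consequences.

\begin{Lemma}\label{derived} Let $G$ be a connected reductive group with derived group $G'$. Then $D(BG)=0$ if and only if $D(BG')=0$.
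\end{Lemma}

\pf Let $Z$ be the identity component of the centre. The group $G'\times Z$ is the fibre product of $G$ and $Z$ over the torus $G/G'$. In suitable coordinates, the isogeny $Z\ra G/G'$ is a product of power maps. So $BG'\times BZ$ is obtained from $BG$ by extracting roots of line bundles. By lemma \ref{roots}, $D(BG)$ vanishes exactly when $D(BG'\times BZ)$ does. By the projective bundle formula, this happens exactly when $D(BG')=0$. \qed

\begin{Theorem}\label{main} Let $G$ be a complex linear algebraic group which is connected, or more generally whose component group has order prime to $p$. Let $K$ be a finite theory of height one or two at $p$. Then $\cl:\Ka(BG)\ra\Kt(BG)$ is an isomorphism of pro-groups. In particular
\[ \varprojlim_j\ \Om(U_j/G)\otimes_\L K^*\ \cong\ K^*(BG). \]
\end{Theorem}

\pf By lemma \ref{projective}, applied to the finite morphism $BG^0\ra BG$, we may assume that $G$ is connected. Passing to a Levi subgroup, we may assume that it is reductive. We prove $D(BG)=0$ by induction on the semisimple rank.

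Suppose first that all simple factors have type $A$. Then the derived group is $(\prod_{i=1}^r SL(n_i))/C$ for a finite central subgroup $C\subset\Gm^r$. Choose an isogeny $\Gm^r\ra\Gm^r$ with kernel $C$. Its graph $S$ is a central torus in $H=\prod GL(n_i)\times GL(1)^r$, and $H/S\cong(\prod GL(n_i))/C$ has the same derived group as $G$. So $D(BG)=0$ by theorem \ref{A} and lemma \ref{derived}.

Now suppose that some simple factor is not of type $A$. Let $E$ be a $G$-torsor on a smooth connected variety $X$, and let $F_\infty$ be a $2$-closure of $\C(X)$. By theorem \ref{surface}(3), the inner twist of $G$ by $E$ has a proper parabolic subgroup over $F_\infty$. So there is a proper parabolic subgroup $P\subset G$ for which the generic fibre of $E/P\ra X$ has a $K(2)$-point. By lemmas \ref{unit} and \ref{projective}, $D(X)\ra D(E/P)$ is injective. Its composite with $E^*$ factors through $D(BP)$, which is zero by induction. Hence $E^*=0$.

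For the last statement, the groups $K^i(U_j/G)$ are finite, so their inverse limit is $K^i(BG)$. \qed

\begin{Corollary} Let $G$ be a compact connected Lie group and $p$ any prime. Then $K(2)^*(BG)$ is concentrated in even degrees. The Morava $E$-theory $E_2^*(BG)$ is concentrated in even degrees and is pro-free over $E_2^*$, and
\[ E_2^*(BG)\cong\varprojlim_{j,a}\ \Om(U_j/G_\C)\otimes_\L E_2^*/(p^a,v_1^a). \]
\end{Corollary}

\pf Apply theorem \ref{main} to the complexification $G_\C$, with $K=K(2)$ and with $K=E_2/(p^a,v_1^a)$. The groups are profinite, so there is no $\varprojlim^1$ term in the limit over $a$. Pro-freeness follows from the evenness of $K(2)^*(BG)$ (\cite{hovstr99}, Proposition 8.4). \qed

\begin{Corollary} Let $G$ be connected reductive with simply connected derived group, and let $T$ be a maximal torus. Let $X$ be a smooth variety with a linearized $G$-action. For every finite theory of height one or two, the restriction $h([X/G])\ra h([X/T])$ is split injective, both for $h=\Ka$ and for $h=\Kt$.
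\end{Corollary}

\pf By repeated use of theorem \ref{surface}(3), a $G$-torsor over a $2$-closed field reduces to a Levi subgroup whose derived group is a product of groups $SL(n_i)$. Hence it is trivial. Let $B$ be a Borel subgroup containing $T$. By lemma \ref{unit}, some class in $\Om(BB)$ pushes forward to a unit in $\Om(BG)$. Pull this class back to $[X/B]$ and use the projection formula. \qed

\section{The Cycle Class Map}

In this section $G$ is connected, and $X_j=U_j/G$. We write
\[ MU^*(BG)\hat\otimes_{MU^*}\F_p=\varprojlim_j\ MU^*(X_j)\otimes_{MU^*}\F_p . \]
To pass from periodic theories to the Chow ring we use the truncated Brown--Peterson spectra $\BP{n}$, formed with the generators $v_i$. Wilson's theorem \cite{wil75} says that for every CW complex $Y$,
\begin{align}\label{wilson}
BP^k(Y)\ra\BP{n}^k(Y)\ \text{ is surjective for }\ k\leq2(p^n+\cdots+p+1).
\end{align}

Let $B=\BP{2}/p$, so that $B^*=\F_p[v_1,v_2]$. We construct $B$ and its quotients as $MU$-modules, by killing regular sequences. The elements killed then act by zero (\cite{ekmm97}, Chapter V). Fix a faithful representation $G\subset GL(N)$. Its Chern classes make $B^*(BG)$ a module over the graded power series ring
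\[ R=B^*[[c_1,\dots,c_N]], \]
which is Noetherian as a graded ring. By Venkov's theorem \cite{ven59}, $H^*(BG,\F_p)$ is finitely generated over $\F_p[c_1,\dots,c_N]$. The Atiyah--Hirzebruch spectral sequence then shows that $B^*(BG)$ is finitely generated over $R$.

Let $A\subset B^*(BG)$ be the image of $\varprojlim_j\Om(X_j)\otimes_\L B^*$, and put $Q=B^*(BG)/A$. The subgroup $A$ is an $R$-submodule. It is therefore finitely generated, and compact in each degree.

\begin{Lemma}\label{bounded} The graded group $Q$ is zero in all sufficiently negative degrees.
\end{Lemma}

\pf Let $\varphi\in B^*$ be homogeneous and irreducible. Put $v=v_2$ if $\varphi$ is a multiple of $v_1$, and $v=v_1$ otherwise. Then $K=(B/\varphi)[v^{-1}]$ is a finite theory of height two or one. The ring $\hat R=K^*[[c_1,\dots,c_N]]$ is a completion of a localization of $R/\varphi$, so it is flat over $R/\varphi$. We claim that
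\begin{align}\label{basechange} (B/\varphi)^*(BG)\otimes_{R/\varphi}\hat R\ \cong\ K^*(BG). \end{align}
More generally, this holds for the Borel construction of any finite $U(N)$-CW complex. By the projective bundle formula, it is enough to prove it for finite complexes of the maximal torus. Both sides are cohomology theories, so it is enough to treat orbits. An orbit is a product of unit circles of characters, and the Gysin sequence reduces us to a point. There the claim is clear. Taking the quotient of $U(N)$ by a maximal compact subgroup of $G$ gives (\ref{basechange}).

Since $B^*(BG)/\varphi$ embeds in $(B/\varphi)^*(BG)$, flatness shows that $B^*(BG)\otimes_R\hat R$ embeds in $K^*(BG)$. The image of $A\otimes_R\hat R$ in $K^*(BG)$ is dense by theorem \ref{main}. It is finitely generated over $\hat R$, hence closed. So it is everything, and $Q\otimes_R\hat R=0$.

Let $J=(c_1,\dots,c_N)$. We have shown that the finitely generated graded $B^*$-module $Q/JQ$ has zero fibre at every closed point of $\mathrm{Proj}\,B^*$. So it is finite-dimensional. Lift a homogeneous basis to elements $q_i\in Q$. Modulo any power $J^kQ$, every element of $Q$ is an $\F_p[c_1,\dots,c_N]$-combination of the $q_i$. An element of degree less than that of all the $q_i$ therefore lies in $\bigcap_kJ^kQ$, which is zero by Krull's theorem. \qed

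\begin{Lemma}\label{injective} Multiplication by $v_2$ is injective on $Q^m$ for $m<2(p^2+p)$.
\end{Lemma}

\pf By (\ref{wilson}) for $n=1$, the map $\BP2^k(Y)\ra\BP1^k(Y)$ is onto for $k\leq2p+2$. By the long exact sequence, $v_2$ is injective on $\BP2^k(Y)$ for $k\leq2(p^2+p)+1$. The group $B^m(BG)$ is the reduced $\BP2^{m+2}$ of the smash product of $BG_+$ with the Moore space $S^1\cup_pe^2$. Hence $v_2$ is injective on $B^m(BG)$ for $m<2(p^2+p)$. This proves the lemma for odd $m$, where $A$ is zero.

Now let $m=2i$ and $y\in B^m(BG)$. Suppose that $v_2y$ is the image of $u\in\varprojlim\Om(X_j)\otimes_\L B^*$. The codimension of $u$ is $i-p^2+1\leq p$. The class $v_2y$ maps to zero in $K(1)^*(BG)$, where $K(1)=(B/v_2)[v_1^{-1}]$. By theorem \ref{main} at height one, the image of $u$ in each $\Om(X_j)\otimes_\L\F_p[v_1]$ is killed by a power of $v_1$.

We show that this group has no $v_1$-torsion in codimension at most $p$. For a smooth variety $X$, the group $\Om(X)\otimes_\L\F_p[v_1]$ is the part $k(1)^{2*,*}(X)$ of motivic connective Morava $K$-theory, and the cofibre of $v_1$ on $k(1)$ represents motivic cohomology with coefficients $\F_p$ (\cite{hoy15}, \cite{levtri15}). So the kernel of $v_1$ in codimension $l$ is a quotient of $H^{2k-1,k}(X,\F_p)$, where $k=l-p+1$. This group is zero for $k\leq0$, and it is $H^1_{et}(X,\mu_p)$ for $k=1$. As $G$ is connected, $X_j$ is simply connected for large $j$, and the claim follows.

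Thus the restriction of $u$ to each $X_j$ is divisible by $v_2$. Classes on $X_j$ lift to the inverse limit, so $v_2y$ lies in the closure of $v_2A$. By compactness, $v_2y=v_2a$ for some $a\in A$. By the first paragraph, $y=a$. \qed

\begin{Theorem}\label{cycle} Let $G$ be a connected complex linear algebraic group and $p$ a prime. The cycle class map
\[ CH^*(BG)/p\ra MU^*(BG)\hat\otimes_{MU^*}\F_p \]
is surjective in every topological degree $m<2(p^2+p)$. In particular the target is zero in the odd degrees of this range.
\end{Theorem}

\pf By lemmas \ref{bounded} and \ref{injective}, $Q^m=0$. For a finite complex $Y$ we have $MU^*(Y)\otimes_{MU^*}\F_p=BP^*(Y)\otimes_{BP^*}\F_p$. The groups $BP^m(X_j)/p$ are finite, so an element of degree $m$ in the target lifts to a compatible sequence $y_j\in BP^m(X_j)/p$. The image of this sequence in $B^m(BG)$ comes from some $u\in\varprojlim\Om(X_j)\otimes_\L B^*$. We claim that the image of $u$ in $CH^*(BG)/p$ maps to the given element.

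Fix $j$. Let $w\in BP^m(X_j)$ be the difference between a lift of $y_j$ and the realization of a lift of $u$ to $\Om(X_j)$. Then $w$ maps to zero in $B^m(X_j)$. It is enough to show that $w$ lies in $(p,v_3,v_4,\dots)BP^*(X_j)$.

The image of $w$ in $\BP2^m(X_j)$ is $pz$ for some $z$, and $z$ lifts to $BP^m(X_j)$ by (\ref{wilson}). So we may assume that $w$ vanishes in $\BP2^m(X_j)$. Suppose that $w$ vanishes in $\BP{n-1}^m(X_j)$, with $n\geq3$. Then its image in $\BP n^m(X_j)$ is $v_nz$, where $z$ has degree
\[ m+2(p^n-1)\leq2(p^n+\cdots+p+1). \]
Again $z$ lifts by (\ref{wilson}). After subtracting a multiple of $v_n$, the class $w$ vanishes in $\BP n^m(X_j)$. For large $n$ this group equals $BP^m(X_j)$, so the process ends with $w=0$. \qed

\end{document}
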